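# Well-packed ideals in complex cubic fields: the cubic case of McMullen's conjecture and the sharpness of Minkowski's bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every cubic field with one complex place has infinitely many ideal classes with packing density bounded below. This is the cubic case of a conjecture of McMullen. In fact, the packing densities in each such field are dense in an interval. We also prove that Minkowski's bound for the least norm in an ideal class of the maximal order is sharp, up to a constant, for infinitely many complex cubic fields.

## 1. Introduction

An *ideal* of a number field $K$ will mean a $\mathbb Z$-lattice $I\subset K$ of full rank, that is, a fractional ideal of some order. Its *class* is $\{xI:x\in K^\times\}$. Its *packing density*

$$\delta(I)=\frac{\min\{|N(x)|:0\ne x\in I\}}{|\operatorname{disc} I|^{1/2}}$$

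depends only on the class, and $\delta(I)\le1$ by Minkowski's theorem. Each class gives a compact torus orbit in the space of unimodular lattices. A lower bound for $\delta$ confines these orbits to a compact set.

If $I$ is a fractional $\mathcal O_K$-ideal, then $\delta(I)|d_K|^{1/2}$ is the least norm of an integral ideal in the inverse class.

For totally real fields of a fixed degree at least 3, only finitely many classes are expected to satisfy $\delta(I)\ge\delta>0$. This conjecture goes back to Cassels, Swinnerton-Dyer and Margulis; see [ELMV]. When the unit group has rank one, the opposite behaviour is expected. We treat two forms of this question.

### A fixed field

Every real quadratic field has infinitely many classes with $\delta(I)\ge\delta_K>0$. This is due to Woods [Wo] for $\mathbb Q(\sqrt5)$ and to Wilson [Wi] in general. McMullen [Mc] gave a geometric proof and conjectured the same conclusion for every number field of unit rank one.

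His methods apply to the cases governed by $\mathrm{SL}_2$: real quadratic fields, and totally complex quartic fields with a quadratic subfield. The later progress [Me, KKOS], including the consequences of the proof of Zaremba's conjecture [Sh, Zh], concerns quadratic fields. To my knowledge, the conjecture was not known for any cubic field.

**Theorem 1.** *Let $K$ be any cubic field with one complex place. There is $\delta_K>0$ such that the closure of $\{\delta(I):I\subset K\}$ contains $[0,\delta_K]$. In particular, $K$ has infinitely many ideal classes with $\delta(I)\ge\delta_K/2$.*

**Corollary 2.** *View $K$ as a subfield of $\mathbb R$. There are $c_K>0$ and infinitely many $(\alpha,\beta)\in K^2$, with the points $(1:\alpha:\beta)$ pairwise inequivalent under $\mathrm{GL}_3(\mathbb Z)$, such that*
$$q\max(\|q\alpha\|,\|q\beta\|)^2\ge c_K\quad\text{for all integers }q\ge1.$$

### Maximal orders

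Einsiedler, Lindenstrauss, Michel and Venkatesh [ELMV] studied whether Minkowski's bound $O(|d_K|^{1/2})$ can be improved to $o(|d_K|^{1/2})$, and conjectured that it can for totally real fields of degree at least 3. Bourgain and Kontorovich [BK] proved that it cannot for real quadratic fields.

For complex cubic fields, the only lower bounds I know come from comparing a large class number with the number of ideals of small norm, as in [ELMV]. That argument loses a power of $\log|d_K|$. We remove the loss.

**Theorem 3.** *For every $\eta>0$ there is $\delta>0$ with the following property. For all large $Y$, there are at least $Y^{1-\eta}$ pairs $(K,\mathcal C)$, where $K$ is a complex cubic field with $|d_K|\le Y$ and $\mathcal C\in\mathrm{Cl}(\mathcal O_K)$, such that every integral ideal in $\mathcal C$ has norm at least $\delta|d_K|^{1/2}$. At least $Y^{1/2-\eta}$ distinct fields occur.*

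The constant in Theorem 1 depends on $K$. McMullen's conjecture for quartic fields with no quadratic subfield is not settled here.

### Method

The starting point is the construction of Cheung, Wang and Zhang [CWZ]. They code orbits of $\operatorname{diag}(e^{-2t},e^t,e^t)$ by a horseshoe carrying an $\mathrm{SL}_2(\mathbb R)$-cocycle. A periodic word with elliptic fibre return gives a compact torus. A long run of one letter contributes an irrational rotation, and the limiting phase is a continuous parameter for the depth of the torus. Their words $\mathsf a^n\mathsf b$ give well-packed cubic ideals, but with no control of the field or of the maximality of the order.

For Theorem 1 we find an identity that keeps a word with *two* defects inside the given field, and then apply their phase argument. Words with two defects are used for $\mathrm{SL}_2$ in [Wi, Mc, Me].

For Theorem 3 we build a horseshoe of almost full entropy, choosing each letter to keep the fibre elliptic, and then sieve. The use of large entropy together with a multiplicity bound comes from [BK]. We do not need expansion in thin groups.

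Sections 2 and 3 are independent, and each has its own notation.

## 2. A fixed field

Let $x_1\in\mathbb R$, $x_2$ and $x_3=\overline{x_2}$ be the conjugates of $x\in K$. We identify $K$ with its image in
$$V=\{x\in\mathbb C^3:x_1\in\mathbb R,\ x_3=\overline{x_2}\}.$$
On $V$ put $N(x)=x_1|x_2|^2$, and let $|x|$ be the maximum norm. An element $t\in K$ also denotes the matrix $\operatorname{diag}(t_1,t_2,t_3)$. Implied constants in this section may depend on $K$.

### 2.1. The identity

Let $d=d_K\le-23$ and $\mu=1+\sqrt d$. Put
$$a=\mu^3+\bar\mu^3,\qquad b=\mu^3-\bar\mu^3,\qquad u=2\mu^2\bar\mu,\qquad v=2\mu\bar\mu^2.$$
All four are nonzero, since $\mu^3=(1+3d)+(3+d)\sqrt d$. They satisfy
$$uv=a^2-b^2,\qquad u^2=v(a+b),\qquad v^2=u(a-b).\tag{1}$$

For $t\in K^\times$, define linear maps $B$ and $L=L(t)$ of $\mathbb C^3$ by
$$(B\xi)_i=\xi_i+\frac{u\xi_j+v\xi_k}{a},$$
$$(L\xi)_i=(t_i^2-t_jt_k)\xi_i+\frac{t_i}{b}\Big[a(t_j-t_k)\xi_i+u(t_k-t_i)\xi_j+v(t_i-t_j)\xi_k\Big],$$
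where $(i,j,k)$ runs over the cyclic permutations of $(1,2,3)$.

The involution
$$(a,b,u,v)\longmapsto(b,a,-u,v)\tag{2}$$
preserves the relations (1). Let $B'$ and $L'$ be obtained from $B$ and $L$ by this substitution.

**Lemma 4.** *The maps $B,B',L,L'$ send $K$ into $K$, and*
$$BB'=1,\qquad L\,t\,B=t\,L',\qquad L'\,t\,B'=t\,L.\tag{3}$$

*Proof.* The Galois closure $\widetilde K$ has group $S_3$, and $K$ is the set of $\xi\in\widetilde K^3$ with $\sigma(\xi_i)=\xi_{\sigma i}$ for all $\sigma$ and $i$. Even permutations preserve the cyclic order and fix $a,b,u,v$. Odd permutations reverse the cyclic order and send $(a,b,u,v)$ to $(a,-b,v,u)$. All four defining formulas are unchanged when this last substitution is combined with $j\leftrightarrow k$. So all four maps preserve $K$.

Let $C$ be the cyclic shift, $(C\xi)_i=\xi_j$. By (1),
$$(a+uC+vC^2)(b-uC+vC^2)=ab,$$
which says $BB'=1$.

Now put
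$$P=t_1^2-t_2t_3,\quad \alpha=t_1(t_2-t_3),\quad\beta=t_2(t_3-t_1),\quad\gamma=t_3(t_1-t_2).$$
Then $\alpha+\beta+\gamma=0$, and the first row of $b\,t^{-1}Lt$ is $(bP+a\alpha,\ u\beta,\ v\gamma)$. By (1),
$$(bP+a\alpha,\ u\beta,\ v\gamma)\begin{pmatrix}a&u&v\\v&a&u\\u&v&a\end{pmatrix}=b\,\big(aP+b\alpha,\ u(P-\gamma),\ v(P+\beta)\big).$$
The square matrix is $aB$. Since $P-\gamma=t_1(t_1-t_3)$ and $P+\beta=t_1(t_1-t_2)$, the right side is the first row of $abL'$. Cyclic symmetry gives the other rows, so $LtB=tL'$. Applying (2) gives the last identity. ∎

Thus $L\cdot(tBtB^{-1})=t^2L$. When $L$ is invertible, the word $tBtB^{-1}$ is conjugate to $t^2$, although the defect $B$ does not depend on $t$.

### 2.2. The ideals

Put $\mathcal O=\mathcal O_K$ and $\mathcal O'=B'\mathcal O$. Apply Dirichlet's unit theorem to the multiplier order of $\mathcal O'$. This gives a unit $\epsilon$ preserving both lattices, with $\epsilon_1>1$ and hence $N(\epsilon)=1$.

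Let $\omega=\arg\epsilon_2$. Then $\omega/\pi$ is irrational. Otherwise some positive power of $\epsilon$ would have two equal conjugates, and would be a rational unit greater than 1.

For $t=\epsilon^n$, define
$$I_n=L(t)\,\mathcal O,\qquad I_n'=L'(t)\,\mathcal O'.$$
By (3), $tI_n=L'tB'\mathcal O=L'\mathcal O'$ and $tI_n'=LtB\mathcal O'=L\mathcal O$. That is,
$$tI_n=I_n',\qquad tI_n'=I_n.\tag{4}$$

Put $Z=t_1/|t_2|$, which tends to infinity with $n$, and
$$D=\operatorname{diag}(t_1^2,\ t_1|t_2|,\ t_1|t_2|).$$
Reading off the leading terms of $L$ and $L'$ gives
$$D^{-1}L=M_{n\omega}+O(Z^{-1}),\qquad D^{-1}L'=M'_{n\omega}+O(Z^{-1}).\tag{5}$$
Here, with $z=e^{i\theta}$,
$$M_\theta=\frac1b\begin{pmatrix}b&-u&v\\0&-(az+b\bar z)&uz\\0&-v\bar z&a\bar z-bz\end{pmatrix},$$
and $M'_\theta$ is obtained by (2). Both matrices preserve $V$. By (1),
$$\det M_\theta=\frac ab(z^2-\bar z^2),\qquad\det M'_\theta=\frac ba(z^2-\bar z^2).\tag{6}$$

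For $0<\theta<\pi/2$, define
$$m(\theta)=\inf_{0\ne\xi\in\mathcal O}|N(M_\theta\xi)|,\qquad m'(\theta)=\inf_{0\ne\xi\in\mathcal O'}|N(M'_\theta\xi)|.$$

**Lemma 5.** *The functions $m$ and $m'$ are continuous on $(0,\pi/2)$, and both are $\asymp\sin^22\theta$.*

*Proof.* We treat $m$. The proof for $m'$ is the same, with $(B',\mathcal O)$ replaced by $(B,\mathcal O')$. We have
$$N(M_\theta\xi)=(B'\xi)_1\,|A_\theta\xi_2|^2,\qquad A_\theta w=\frac{-(az+b\bar z)w+uz\bar w}{b}.$$
The real-linear map $A_\theta$ of $\mathbb C$ has determinant $\det M_\theta$. Its larger singular value is $(|az+b\bar z|+|u|)/|b|\asymp1$. So its smaller singular value $s_\theta$ is $\asymp\sin2\theta$.

For the lower bound it suffices to show that
$$|(B'\xi)_1|\,|\xi_2|^2\gg1\qquad(0\ne\xi\in\mathcal O).\tag{7}$$
Note that $(B'\xi)_1=\xi_1+O(|\xi_2|)$. If $|\xi_1|\ge C_0|\xi_2|$ for a suitable constant $C_0$, the left side of (7) is at least $|N(\xi)|/2$. Otherwise $|(B'\xi)_2|\ll|\xi_2|$, and the left side is $\gg|N(B'\xi)|$. Norms of nonzero elements of the fixed lattices $\mathcal O$ and $\mathcal O'$ are bounded away from zero, so (7) follows.

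For the upper bound, fix $0\ne\xi^0\in\mathcal O$ and take $\xi=\epsilon^k\xi^0$ with $k\to+\infty$. Then $(B'\xi)_1/\xi_1\to1$. Since $\omega/\pi$ is irrational, along a subsequence the direction of $\xi_2$ tends to the direction most contracted by $A_\theta$. Hence $m(\theta)\le|N(\xi^0)|s_\theta^2$.

Finally, $|A_{\theta'}w|/|A_\theta w|\to1$ as $\theta'\to\theta$, uniformly in $w\ne0$. This proves continuity. ∎

**Proposition 6.** *Suppose $n\to\infty$ along a sequence with $n\omega\to\theta\in(0,\pi/2)$ modulo $2\pi$. Then $I_n$ is an ideal for all large $n$ in the sequence, and*
$$\delta(I_n)\longrightarrow\varphi(\theta):=\frac{\min(m(\theta),m'(\theta))}{2\,|a/b|\,|d|^{1/2}\sin2\theta}.$$

*Proof.* By (5) and (6), for large $n$ the matrices $D^{-1}L$ and $D^{-1}L'$ are bounded and have bounded inverses, with bounds depending on $\theta$. So $I_n$ is an ideal, and
$$\frac{|\operatorname{disc}I_n|^{1/2}}{\det D}\longrightarrow2\,|a/b|\,|d|^{1/2}\sin2\theta.$$

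By (4), $|N|$ has the same minimum on $I_n\setminus\{0\}$ as on $I_n'\setminus\{0\}$. Write this minimum as $\nu_n\det D$. We must show that $\nu_n\to\min(m(\theta),m'(\theta))$.

Since $N(Dy)=N(y)\det D$, testing on $L\xi$ and $L'\xi$ for fixed $\xi$ gives
$$\limsup\nu_n\le\min(m(\theta),m'(\theta)).$$

Conversely, take $x\in I_n$ attaining the minimum. Multiplication by $t$ preserves $N$ and $I_n\cup I_n'$, and it multiplies $|x_1/x_2|$ by $Z$. We may therefore replace $x$ by a minimal vector in $I_n\cup I_n'$ for which $y=D^{-1}x$ satisfies
$$Z^{-1/2}\le|y_1/y_2|\le Z^{1/2}.$$
Then $|y_1|$ and $|y_2|$ are both at least $Z^{-1/2}|y|$.

Suppose $x=L\xi$ with $\xi\in\mathcal O$. Then $|\xi|\ll_\theta|y|$, so (5) gives $|M_{n\omega}\xi-y|\ll_\theta Z^{-1}|y|$. Each coordinate of $M_{n\omega}\xi$ therefore agrees with that of $y$ up to a factor $1+O_\theta(Z^{-1/2})$. Hence
$$\nu_n=|N(y)|\ge(1-o(1))\,m(n\omega).$$
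If $x\in I_n'$, the same bound holds with $m'$. The continuity in Lemma 5 finishes the proof. ∎

**Proof of Theorem 1.** By Lemma 5, $\varphi$ is continuous on $(0,\pi/2)$ and $\varphi(\theta)\asymp\sin2\theta$. So it takes every value in $(0,\delta_K]$, where $\delta_K=\varphi(\pi/4)>0$. Every $\theta$ is a limit point of $(n\omega)$ modulo $2\pi$, so Proposition 6 gives the first assertion. In particular, $\delta$ takes infinitely many values above $\delta_K/2$, and different values come from different classes. ∎

**Proof of Corollary 2.** Let $\delta(I)\ge\delta_K/2$, and scale $I$ by a real number to have covolume one in $V$. On the scaled lattice $|N|\gg1$ away from zero. By Mahler's criterion it has a basis $e_0,e_1,e_2$ of bounded size.

Order the basis so that $(1,0,0)$ is proportional to $e_0+\alpha e_1+\beta e_2$ with $|\alpha|,|\beta|\le1$. The point $(1:\alpha:\beta)$ is given by the real embedding of a basis of the trace dual $I^\vee$. Thus $\alpha,\beta\in K$, and the $\mathrm{GL}_3(\mathbb Z)$-orbit of this point determines the class of $I$.

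Given $q\ge1$, let $p_1,p_2$ be the integers nearest to $q\alpha,q\beta$, and put $x=qe_0+p_1e_1+p_2e_2$. Then $|x_1|\ll q$ and $|x_2|\ll\max(\|q\alpha\|,\|q\beta\|)$. The claim follows from $|N(x)|\gg1$. ∎

## 3. Maximal orders

Let $G=\mathrm{SL}_3(\mathbb R)$ and $\Gamma=\mathrm{SL}_3(\mathbb Z)$, with $\operatorname{vol}(G/\Gamma)=1$. The principal congruence subgroup $\Gamma(q)$ has index $V(q)=|\mathrm{SL}_3(\mathbb Z/q)|\le q^8$. Norms are Euclidean or operator norms, and implied constants are absolute unless indicated.

Besides textbook algebraic number theory, we use two results.

* **Uniform decay of matrix coefficients** (Cowling and Howe; see [KS, §3] and [Oh]). There are $\kappa_0>0$ and a Sobolev norm $\mathcal S$ such that
$$|\langle\pi(h)\Phi,\Psi\rangle|\ll\|h\|^{-\kappa_0}\mathcal S(\Phi)\mathcal S(\Psi)$$
for all $h\in G$ and all smooth vectors in any unitary representation $\pi$ of $G$ without nonzero invariant vectors.
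* **Davenport–Heilbronn** [DH]. There are $O(Y)$ cubic fields with $|d_K|\le Y$.

### 3.1. Coordinates and letters

For a column $x\in\mathbb R^2$, a row $y\in\mathbb R^2$ and $A\in\mathrm{GL}_2^+(\mathbb R)$, put
$$n^-(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad m(A)=\begin{pmatrix}(\det A)^{-1}&0\\0&A\end{pmatrix},\quad n^+(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix}.$$
The products $[x,A,y]=n^-(x)m(A)n^+(y)$ give coordinates on the open set $\{g_{11}>0\}$.

Let $a_T=\operatorname{diag}(T^2,T^{-1},T^{-1})$. Then
$$a_T^{-1}[x,A,y]\,a_T=[T^3x,\ A,\ T^{-3}y].\tag{8}$$
If $s=1+yx'>0$, block multiplication gives
$$[x,A,y]\,[x',A',y']=\Big[x+\tfrac{\det A}{s}Ax',\ \ A\big(1-\tfrac{x'y}{s}\big)A',\ \ y'+\tfrac{\det A'}{s}yA'\Big].\tag{9}$$

Fix $e=1/100$. Let $J$ be the rotation by $\pi/2$, and let $\mathcal E=\{E:\|E-J\|\le2e\}$. For $E\in\mathcal E\cup\{1\}$, define
$$\mathcal L_T(E)=\big\{[x,\ T^{-1}E^{-1}F,\ y]:\ |x|<e,\ |y|<e,\ \|F-J\|<e\big\}.$$
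Appending a letter from this set will bring a fibre coordinate $E$ back close to $J$.

The next lemma is counting by mixing, as in [EM].

**Lemma 7.** *There are absolute constants $\kappa,c\in(0,1]$ and $T_0\ge2$ with the following property. Let $T\ge T_0$ and $q\le T^\kappa$, and let $\mathcal R$ be a coset of $\Gamma(q)$ in $\Gamma$. Then:*

*(a) $|\mathcal R\cap\Omega a_T\Omega|\ll_\Omega T^6/V(q)$ for every compact $\Omega\subset G$;*

*(b) $|\mathcal R\cap\mathcal L_T(E)|\ge c\,T^6/V(q)$ for every $E\in\mathcal E\cup\{1\}$.*

*Proof.* Let $h=m(T^{-1}F)$, with $F$ in a fixed compact set. For a nonzero function $0\le\phi\in C_c^\infty(G)$, put
$$w(\gamma)=\int_G\phi(g)\,\phi(h^{-1}g\gamma)\,dg.$$
The functions $\sum_{\gamma\in\Gamma(q)}\phi(g\gamma)$ and $\sum_{\gamma\in\mathcal R}\phi(g\gamma)$ on $G/\Gamma(q)$ have Sobolev norms $O_\phi(1)$, because only $O_\phi(1)$ summands are nonzero at any point. Unfolding their matrix coefficient gives
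$$\sum_{\gamma\in\mathcal R}w(\gamma)=\frac{(\int\phi)^2}{V(q)}+O_\phi(T^{-2\kappa_0}).\tag{10}$$
Take $\kappa=\min(1,\kappa_0/8)$. The error is then $O_\phi(T^{-\kappa_0}/V(q))$.

By (8), every small compact neighbourhood $U$ of $1$ satisfies
$$\operatorname{vol}(U\cap hUh^{-1})\asymp_UT^{-6}.$$

For (a), take $h=a_T$ and $\phi\ge1$ on $U\Omega\cup U\Omega^{-1}$. If $\gamma=\omega_1h\omega_2$ with $\omega_i\in\Omega$, the integrand is at least 1 on $(U\cap hUh^{-1})\omega_1^{-1}$. So $w(\gamma)\gg T^{-6}$, and (10) gives (a).

For (b), take $h=m(T^{-1}E^{-1}J)$. By (9), there is a small $U$, independent of $T$ and $E$, with $U^{-1}hU\subset\mathcal L_T(E)$. Take $\phi\le1$ supported in $U$. Then $w$ vanishes outside $\mathcal L_T(E)$. If $g$ and $g'$ both contribute to $w(\gamma)$, then
$$g'g^{-1}\in UU^{-1}\cap hUU^{-1}h^{-1}.$$
So $w(\gamma)\ll T^{-6}$, and (10) gives (b) for large $T$. ∎

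### 3.2. Random words with elliptic return

We may assume $\eta\le\kappa/8$. Let $p_0$ be a large absolute constant, to be chosen below, and set
$$q=\prod_{p\le p_0}p^2,\qquad H=V(q)/c.$$
Then fix $T\ge T_0$ so large that
$$q\le T^{\kappa/2},\qquad H\le T^\eta.\tag{11}$$
Let $\gamma_*\in\Gamma$ be the companion matrix of $\xi^3-\xi-1$. This polynomial has discriminant $-23$.

Define a random path in $\Gamma$, starting from $\gamma_0=1$. Given $\gamma_j=[x_j,T^{-j}E_j,y_j]$, choose $g$ uniformly among the elements of $\Gamma\cap\mathcal L_T(E_j)$ with $\gamma_jg\equiv\gamma_*\pmod q$. Put $\gamma_{j+1}=\gamma_jg$.

**Lemma 8.** *The process is well defined. Along every path,*
$$|x_j|,|y_j|\le2e,\qquad E_j\in\mathcal E\ \ (j\ge1),\qquad|x_l-x_j|\le T^{-3j}\ \ (l\ge j).\tag{12}$$
*There is an absolute compact set $\Omega$ such that, if $p_0$ is large enough, then for all $i\le r$ and all $\gamma\in\Gamma$,*
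$$\gamma_i^{-1}\gamma_r\in\Omega\,a_{T^{r-i}}\,\Omega,\qquad\Pr(\gamma_r=\gamma\mid\gamma_0,\dots,\gamma_i)\le(HT^{-6})^{r-i}.\tag{13}$$

*Proof.* At the first step, $|x_1|$, $|y_1|$ and $\|E_1-J\|$ are less than $e$. For $j\ge1$ and $g=[x',T^{-1}E_j^{-1}F,y']$, formula (9) gives inductively
$$|x_{j+1}-x_j|\le2eT^{-3j},\qquad\|E_{j+1}-F\|\le3e^2,\qquad|y_{j+1}-y'|\le4eT^{-3}.$$
These imply (12). By Lemma 7(b), there are at least $T^6/H$ choices at each step.

Consider two paths, possibly equal, with $\gamma_r=\gamma_r'$. For $i\le l\le r$ we have $|x_l'-x_i|\le2T^{-3i}$. By (8),
$$\gamma_i^{-1}\gamma_l'=n^+(-y_i)\,m(E_i)^{-1}\,n^-\big(T^{3i}(x_l'-x_i)\big)\ a_{T^{l-i}}\ m(E_l')\,n^+(y_l').$$
This lies in $\Omega a_{T^{l-i}}\Omega$ for an absolute compact set $\Omega$.

Taking $l=i$ gives $\gamma_i^{-1}\gamma_i'\in\Omega^2\cap\Gamma(q)$, and this intersection contains only the identity when $p_0$ is large. So the endpoint determines the path. The probability bound follows. ∎

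From now on $r$ is large and $X=T^r$. An *endpoint* is a possible value of $\gamma_r$. By (11) and (13),
$$\Pr(\gamma_r=\gamma)\le X^{-6+\eta}.\tag{14}$$

**Lemma 9.** *Every endpoint $\gamma$ has an irreducible characteristic polynomial*
$$f(\xi)=\xi^3-s_1\xi^2+s_2\xi-1,\qquad|s_1|\ll X^2,\quad|s_2|\ll X,\quad0<-\operatorname{disc}f\ll X^6.$$
*Let $\vartheta\asymp X^2$ be its real root. Let $I_\gamma\subset\mathbb Q(\vartheta)$ be an ideal isomorphic to the $\mathbb Z[\vartheta]$-module $\mathbb Z^3$ on which $\vartheta$ acts as $\gamma$. Then $\delta(I_\gamma)\gg_T1$, uniformly in $r$.*

*Moreover, each $\mathrm{GL}_3(\mathbb Z)$-conjugacy class contains $O(\log X)$ endpoints.*

*Proof.* The map
$$x\longmapsto x_r+X^{-3}\frac{\det E_r}{1+y_rx}\,E_rx$$
sends the disc $|x|\le3e$ into itself. So it has a fixed point $x_*$, and $|x_*-x_r|\ll X^{-3}$. With $s=1+y_rx_*$, formula (9) gives
$$n^-(-x_*)\,\gamma\,n^-(x_*)=m(A)\,n^+(y_r/s),\qquad A=X^{-1}E_*,\quad\|E_*-J\|\le3e.$$

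Every matrix within $3e$ of $J$ has non-real eigenvalues. By compactness, $A=P(\lambda^{-1}R)P^{-1}$, where $P\in\mathrm{SL}_2(\mathbb R)$ is bounded, $R\neq\pm1$ is a rotation, and $\lambda\asymp X$. The equation $w((\det A)A-1)=y_r/s$ has a bounded solution $w$. Therefore
$$\gamma=h\,a_\lambda\,m(R)\,h^{-1},\qquad h=n^-(x_*)\,n^+(w)\,m(P),\tag{15}$$
with $h$ bounded by an absolute constant.

The eigenvalues of $\gamma$ are $\vartheta=\lambda^2>1$ and a non-real pair of modulus $\lambda^{-1}$. This gives the stated bounds. It also gives irreducibility, since $\pm1$ are not roots.

*The packing density.* Let $\Lambda=h^{-1}\mathbb Z^3\subset\mathbb R\times\mathbb R^2$. The isomorphism $I_\gamma\to\Lambda$ extends to a linear map $\mathbb R\times\mathbb C\to\mathbb R\times\mathbb R^2$ that intertwines $\vartheta$ with $a_\lambda m(R)$. Such a map is a scaling on the first factor and a similarity on the second. Hence
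$$\delta(I_\gamma)=\tfrac12\min\{|v_1|\,|v'|^2:0\ne(v_1,v')\in\Lambda\}.$$

For $0\le j\le r$, the matrix
$$a_{T^j}^{-1}h^{-1}\gamma_j=m(P)^{-1}\,n^+(-T^{-3j}w)\,n^-\big(T^{3j}(x_j-x_*)\big)\,m(E_j)\,n^+(y_j)$$
is bounded, and its columns form a basis of $a_{T^j}^{-1}\Lambda$. So the nonzero vectors of $a_S^{-1}\Lambda$ have length $\gg_T1$ for $1\le S\le\lambda$. Since $a_\lambda^{-1}\Lambda=m(R)\Lambda$, the same holds for every $S>0$. Choosing $S$ with $S^{-2}|v_1|=S|v'|$ gives $|v_1||v'|^2\gg_T1$.

*Conjugate endpoints.* Fix $\gamma$, and let $\gamma'=k\gamma k^{-1}$ be another endpoint. Replacing $k$ by $-k$ if necessary, assume $k\in\Gamma$. By (15) for both endpoints, $k=h'a_So\,h^{-1}$ with $o$ block diagonal and orthogonal. After multiplying $k$ on the right by a power of $\gamma$, we may assume $1\le S<\lambda$.

If two such elements $k,\tilde k$ have parameters $S$ in the same dyadic interval, then $\tilde kk^{-1}$ is a bounded integer matrix. So there are $O(\log X)$ possibilities for $k$. ∎

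### 3.3. Multiplicity of a characteristic polynomial

**Lemma 10.** *For every $\varepsilon>0$, at most $O_\varepsilon(X^{3+\varepsilon})$ endpoints have a given characteristic polynomial $f$.*

*Proof.* Put $\Delta=|\operatorname{disc}f|$ and $\mathfrak o=\mathbb Z[\vartheta]$. Conjugacy classes of integer matrices with characteristic polynomial $f$ correspond to classes of $\mathfrak o$-stable ideals $M$. By Lemma 9, it suffices to show that there are $O_\varepsilon(\Delta^{1/2+\varepsilon})$ such classes.

By Minkowski's theorem, the trace dual $M^\vee$ contains some $x\ne0$ with $|N(x)|\le|\operatorname{disc}M|^{-1/2}$. Then $xM\subset\mathfrak o^\vee=f'(\vartheta)^{-1}\mathfrak o$. So the class of $M$ contains the ideal $\mathfrak a=f'(\vartheta)xM\subset\mathfrak o$, whose index is at most $W=\Delta^{1/2}$.

Take a triangular basis of $\mathfrak a$ with respect to $1,\vartheta,\vartheta^2$. Stability under $\vartheta$ shows that each leading coefficient divides the previous one and divides its own basis vector. After dividing $\mathfrak a$ by an integer, we therefore have
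$$\mathfrak a=\mathbb Z\,kl+\mathbb Z\,l(\vartheta-\rho)+\mathbb Z\,g(\vartheta),\qquad kl^2\le W,$$
with $\rho\in\mathbb Z$ and $g\in\mathbb Z[\xi]$ monic quadratic.

Write $f=(\xi-\rho')g+g_1$ with $\deg g_1\le1$. Since $g_1(\vartheta)\in\mathfrak a$, the polynomial $g_1$ lies in $\mathbb Z\,kl+\mathbb Z\,l(\xi-\rho)$. So $\rho'$ is a root of $f$ modulo $l$, and it determines $g$ modulo $l$. Also $l\,g(\rho)\in\mathfrak a$, so $k\mid g(\rho)$, and hence $k\mid f(\rho)$.

Given $\rho\bmod k$ and $g\bmod l$, the only remaining freedom in $\mathfrak a$ is to add $jl$ to $g$, with $j$ taken modulo $k$. The condition $k\mid g(\rho)$ leaves at most $\gcd(k,l)\le l$ choices of $j$.

Let $\nu(k)$ be the number of roots of $f$ modulo $k$. The number of classes is at most
$$\sum_{kl^2\le W}l\,\nu(k)\nu(l)\le W^{1+\varepsilon}\Big(\sum_{k\ge1}\frac{\nu(k)}{k^{1+\varepsilon}}\Big)^2.$$
We have $\nu(p^j)\le3$ when $p\nmid\Delta$, and $\nu(p^j)\le p^j$ always. So the last series is at most
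$$\zeta(1+\varepsilon)^3\prod_{p\mid\Delta}(1-p^{-\varepsilon})^{-1}\ll_\varepsilon\Delta^\varepsilon.$$
Renaming $\varepsilon$ completes the proof. ∎

### 3.4. The sieve

Call $f=\xi^3-s_1\xi^2+s_2\xi-1$ *bad at $p$* if some integer $\rho$ satisfies $p^2\mid f(\rho)$ and $p\mid f'(\rho)$. This depends only on $f$ modulo $p^2$. For irreducible $f$, Dedekind's criterion says that $f$ is bad at $p$ exactly when $p\mid[\mathcal O_K:\mathbb Z[\vartheta]]$.

**Lemma 11.** *For each $s_2$, at most three residues $s_1\bmod p^2$ make $f$ bad at $p$. The proportion of elements of $\mathrm{SL}_3(\mathbb Z/p^2)$ with bad characteristic polynomial is $O(p^{-2})$.*

*Proof.* We may take $0\le\rho<p$, and $\rho\ne0$ because $f(0)=-1$. The congruence
$$0\equiv\rho f'(\rho)-2f(\rho)=\rho^3-s_2\rho+2\pmod p$$
has at most three solutions. For each of them, $p^2\mid f(\rho)$ determines $s_1$ modulo $p^2$.

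A $3\times3$ matrix over $\mathbb F_p$ with no cyclic vector is a scalar plus a matrix of rank at most one. There are $O(p^6)$ of these, while $|\mathrm{SL}_3(\mathbb F_p)|\asymp p^8$. Their lifts therefore form a proportion $O(p^{-2})$ of $\mathrm{SL}_3(\mathbb Z/p^2)$.

Every other element is conjugate in $\mathrm{GL}_3(\mathbb Z/p^2)$ to a companion matrix. Its centralizer contains the unit group of $(\mathbb Z/p^2)[\xi]/(f)$, which has order at least $p^6/8$. So each of the at most $3p^2$ bad polynomials accounts for at most $8p^{12}$ such elements. Since $V(p^2)\asymp p^{16}$, the lemma follows. ∎

**Proposition 12.** *If $p_0$ is a sufficiently large absolute constant, then for all large $r$ the order $\mathbb Z[\vartheta]$ attached to $\gamma_r$ is maximal with probability at least $1/2$.*

*Proof.* We treat three ranges of primes.

*Small primes, $p\le p_0$.* Here $\operatorname{disc}f\equiv-23\pmod{p^2}$. So $p^2\nmid\operatorname{disc}f$, and $f$ is not bad at $p$.

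*Medium primes, $p_0<p\le X^{\kappa/4}$.* Let $j\ge1$ be least with $p\le T^{j\kappa/4}$. Then $j\le r$, and $qp^2\le T^{j\kappa}$ by (11).

Condition on the path up to time $r-j$. The element $\gamma_{r-j}^{-1}\gamma_r$ lies in $\Omega a_{T^j}\Omega$, and its residue modulo $q$ is fixed. If $f$ is bad at $p$, Lemma 11 confines it to $O(p^{-2}V(p^2))$ residues modulo $p^2$. By Lemma 7(a) and (13),
$$\Pr(f\text{ is bad at }p)\ll p^{-2}\,\frac{T^{6j}}{V(q)}\,(HT^{-6})^j\ll p^{-2}H^{j-1}\le p^{-3/2}.$$
The last step uses $H\le T^{\kappa/8}$ and $T^{(j-1)\kappa/4}<p$.

The implied constant is independent of $p_0$ and $T$. We choose $p_0$ large enough for Lemma 8, and so that these probabilities sum to at most $1/4$.

*Large primes, $p>X^{\kappa/4}$.* We count the polynomials from Lemma 9 that are bad at some such $p$. By Lemma 11, the primes $p\le X^{7/4}$ contribute
$$\ll X\sum_{X^{\kappa/4}<p\le X^{7/4}}\Big(\frac{X^2}{p^2}+1\Big)\ll X^{3-\kappa/4}.$$

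If $p>X^{7/4}$, then $|d_K|\le|\operatorname{disc}f|/p^2\ll X^{5/2}$. By Davenport–Heilbronn there are $O(X^{5/2})$ such fields. Each contains $O(\log X)$ units with $1<\vartheta\ll X^2$. This bound is uniform because fundamental units of complex cubic fields are bounded away from 1: only finitely many cubic algebraic integers have all conjugates of modulus at most 2.

So there are $O(X^{3-\kappa/4})$ polynomials in total. By Lemma 10 and (14), they occur with probability
$$\ll_\varepsilon X^{3-\kappa/4}\,X^{3+\varepsilon}\,X^{-6+\eta}.$$
Taking $\varepsilon=\kappa/16$, this tends to zero as $r\to\infty$. ∎

**Proof of Theorem 3.** By Proposition 12 and (14), at least $\frac12X^{6-\eta}$ endpoints have $\mathbb Z[\vartheta]=\mathcal O_K$. By Lemma 9, each gives a complex cubic field with $|d_K|\le C_1X^6$, where $C_1$ is absolute, and a fractional $\mathcal O_K$-ideal with $\delta(I_\gamma)\ge\delta$. Here $\delta>0$ depends only on $T$, hence only on $\eta$. Every integral ideal in the class $\mathcal C=[I_\gamma]^{-1}$ has norm at least $\delta|d_K|^{1/2}$.

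Given $(K,\mathcal C)$, there are $O(\log X)$ choices of $\vartheta$, and each determines the conjugacy class of $\gamma$. By Lemma 9, the pair arises from $O(\log^2X)$ endpoints. By Lemma 10, each field arises from $O_\eta(X^{3+\eta})$ endpoints.

We therefore obtain $\gg X^{6-\eta}/\log^2X$ pairs and $\gg_\eta X^{3-2\eta}$ fields. Given a large $Y$, take the largest $r$ with $C_1T^{6r}\le Y$. Then $X\asymp_TY^{1/6}$, and both bounds in the theorem follow. ∎
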